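\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\SO}{\mathrm{SO}(2)}
\DeclareMathOperator{\dist}{dist}

\title[Optimal geometric rigidity on the disk]
{The optimal constant in the\\ geometric rigidity estimate on the disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Friesecke, James, and M\"uller proved that the $L^2$-distance of a gradient
from a single rotation is controlled by its $L^2$-distance from the set of all
rotations. We determine the optimal constant on the disk. It equals
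$18+3\sqrt{34}$, almost nine times the Korn constant. Up to rigid motions it is
attained by exactly one map, which doubles the polar angle. Every other bounded
simply connected Lipschitz domain has a strictly larger constant. The proof
rests on a sharp inequality between the $L^1$- and $L^2$-norms of holomorphic
functions, which we obtain from a subharmonic transform of a Nevanlinna-type
counting function.
\end{abstract}
\maketitle

\section{Introduction and main results}

Let $\Omega\subset\R^2$ be a bounded Lipschitz domain. The geometric rigidity
estimate of Friesecke, James, and M\"uller \cite{FJM} states that
\begin{equation}\label{eq:FJM}
 \min_{R\in\SO}\int_\Omega|\nabla u-R|^2\dd A
 \leq C\int_\Omega\dist(\nabla u,\SO)^2\dd A
\end{equation}
for all $u\in H^1(\Omega;\R^2)$. Here matrices carry the Frobenius norm and
$\mathrm dA$ is Lebesgue measure. We write $C(\Omega)$ for the smallest
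admissible constant. It is invariant under similarities of $\Omega$.

Linearizing \eqref{eq:FJM} at the identity gives Korn's inequality, so
$C(\Omega)$ is at least the Korn constant of $\Omega$. For the unit disk $\D$
the latter equals $4$; see Payne and Weinberger \cite{PW}. The problem of the
optimal constant in the nonlinear estimate was taken up by Lewicka and M\"uller
\cite{LM}. They proved that on the whole plane it equals $2$ in the
normalization \eqref{eq:FJM}, which is also the Korn constant of $\R^2$. To our
knowledge, $C(\Omega)$ has not been determined for any bounded domain. We solve
this problem for the disk, where the linear theory no longer gives the answer.
Throughout, $\R^2$ is identified with $\CC$.

\begin{theorem}\label{thm:disk}
The optimal constant in \eqref{eq:FJM} on the disk is
$$C(\D)=18+3\sqrt{34}=35.49\ldots\,.$$
Equality holds with this constant if and only if $u$ is a rigid motion or
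$u=Ru_*+a$ with $R\in\SO$ and $a\in\R^2$, where
$$u_*(re^{i\theta})\coloneqq\sqrt{\tfrac{2}{17}}\,(r+r^2)\,e^{2i\theta}\,.$$
\end{theorem}

The same number solves the corresponding shape optimization problem.

\begin{theorem}\label{thm:shape}
Every bounded simply connected Lipschitz domain $\Omega\subset\R^2$ satisfies
$C(\Omega)\geq18+3\sqrt{34}$, with equality if and only if $\Omega$ is a disk.
\end{theorem}

\begin{remark}
The map $u_*$ is Lipschitz, and its Jacobian is bounded below by a positive
constant. Hence $C(\D)$ does not improve if one admits only orientation
preserving Lipschitz maps. However, $u_*$ is two-to-one, and we do not determine
the optimal constant among injective maps.
\end{remark}

The main work lies in an inequality for the Bergman space $A^2(\D)$ of square
integrable holomorphic functions. Norms are taken with respect to normalized
area, and we set
\begin{equation}\label{eq:lambda}
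 \lambda\coloneqq\frac{2\sqrt2}{3}\qquad\text{and}\qquad
 \kappa\coloneqq1-\lambda=0.0571\ldots\,.
\end{equation}

\begin{theorem}\label{thm:bergman}
Every $f\in A^2(\D)$ satisfies
\begin{equation}\label{eq:bergman}
 \|f\|_1\leq\lambda\|f\|_2+\kappa|f(0)|\,.
\end{equation}
Equality holds for constants and for multiples of $z$.
\end{theorem}

\begin{remark}\label{rem:vector}
Inequality \eqref{eq:bergman} fails for vector-valued holomorphic functions, as
$f=(1,\delta z)$ with small $\delta>0$ shows. It therefore cannot be deduced from
the quadratic means of $f$ on circles alone.
\end{remark}

\subsection{Related results}
Estimate \eqref{eq:FJM} extends earlier work of John \cite{John} and is the basis
for the derivation of nonlinear plate theory in \cite{FJM}. In the linear theory,
Horgan and Payne \cite{HP} related the Korn constant of a regular simply
connected planar domain to the constant in Friedrichs' inequality for conjugate
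harmonic functions \cite{Friedrichs}. Theorem \ref{thm:bergman} takes the place
of Friedrichs' inequality in the nonlinear problem. The splitting of a gradient
into its conformal and anticonformal parts is standard and is also used in
\cite{LM}.

Counting functions and their sub-mean-value property are classical tools for
Hardy and Bergman norms; see \cite{ESS,Shapiro}. We need a nonlinear
strengthening of this property. Its proof uses a convexity criterion of the type
given by Hardy, Littlewood, and P\'olya \cite[Section 3.16]{HLP}. The proof of
Theorem \ref{thm:shape} follows Szeg\H{o}'s method of conformal transplantation
\cite{Szego}, with the centering argument of \cite{Szego,Hersch}.

\subsection{Proof strategy}
In Section \ref{sec:2} we express both sides of \eqref{eq:FJM} through the
complex derivatives of $u$. We also write the two norms in \eqref{eq:bergman} as
integrals of one counting function $N$ over the target plane.

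Section \ref{sec:3} contains the main observation. For an explicit convex
function $\eta$ we have $N=\eta(Y)$, where $Y$ is subharmonic apart from a
logarithmic pole of unit strength at $f(0)$. Exponentiating a harmonic majorant
of $Y$ and applying Parseval's identity then bounds $N$ from above near the
origin in terms of a single circular mean of $Y$.

In Section \ref{sec:4} we bound $N$ from below away from the origin in terms of
the same mean. Concentric circles suffice unless $f$ is close to a constant. In
that case we use circles whose centers move away from the pole.

Finally, in Section \ref{sec:5} we dualize \eqref{eq:bergman} to a bound on the
Bergman projection of a unimodular function. Applied to the phase of
$\partial u$, it gives Theorem \ref{thm:disk}. Transplanting the extremal phase
$z/|z|$ gives Theorem \ref{thm:shape}.

\section{Preliminaries}\label{sec:2}

On a bounded simply connected Lipschitz domain $\Omega$ we use the probability
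measure $\mathrm d\mu\coloneqq\mathrm dA/|\Omega|$, with norms $\|\cdot\|_1$,
$\|\cdot\|_2$ and inner product $\langle\cdot,\cdot\rangle$. Let $P$ be the
orthogonal projection of $L^2(\Omega)$ onto $A^2(\Omega)$, and put
$$Q\coloneqq1-P\qquad\text{and}\qquad P_0v\coloneqq Pv-\int_\Omega v\dd\mu\,.$$
We write $t_+\coloneqq\max\{t,0\}$ and $\log_+t\coloneqq(\log t)_+$.

\subsection{Passing to complex derivatives}
For $u\in H^1(\Omega;\CC)$, set $p\coloneqq\partial u$ and
$q\coloneqq\bar\partial u$. The matrix $\nabla u$ acts by
$\xi\mapsto p\xi+q\bar\xi$. If a rotation $R$ is viewed as a complex number of
modulus one, then $|\nabla u-R|^2=2|p-R|^2+2|q|^2$. After division by
$2|\Omega|$, estimate \eqref{eq:FJM} thus reads $\mathcal L(u)\leq C\mathcal E(u)$,
where
\begin{equation}\label{eq:LE}
\begin{aligned}
 \mathcal L(u)&\coloneqq\|p\|_2^2+\|q\|_2^2+1-2\Big|\int_\Omega p\dd\mu\Big|\,,\\
 \mathcal E(u)&\coloneqq\|p\|_2^2+\|q\|_2^2+1-2\|p\|_1\,.
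\end{aligned}
\end{equation}

\begin{lemma}\label{lem:pq}
Every $u\in H^1(\Omega;\CC)$ satisfies $\|q\|_2\geq\|Qp\|_2$. For each
$p\in L^2(\Omega)$ there is a map $u\in H^1(\Omega;\CC)$ with $\partial u=p$ and
$\|q\|_2=\|Qp\|_2$. It is unique up to an additive constant.
\end{lemma}

\begin{proof}
For $\varphi\in H_0^1(\Omega;\CC)$, integration by parts gives
$\|\partial\varphi\|_2=\|\bar\partial\varphi\|_2=\frac12\|\nabla\varphi\|_2$.
Hence $\partial H_0^1$ is closed in $L^2$, and by Weyl's lemma its orthogonal
complement is $A^2(\Omega)$. Write $Qp=\partial\varphi$ with $\varphi\in H^1_0$,
and $Pp=F'$ with $F$ holomorphic. Since $\Omega$ is Lipschitz, $F\in H^1$. The
$H^1$-solutions of $\partial u=p$ are the maps $u=\varphi+F+\overline G$ with
$G'\in A^2(\Omega)$. As $\bar\partial\varphi$ is orthogonal to $\overline{G'}$,
they satisfy $\|q\|_2^2=\|Qp\|_2^2+\|G'\|_2^2$.
\end{proof}

Until Section \ref{sec:shape} we take $\Omega=\D$.

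\subsection{Functions vanishing at the origin}
This case of Theorem \ref{thm:bergman} is elementary.

\begin{lemma}\label{lem:zero}
If $f\in A^2(\D)$ and $f(0)=0$, then $\|f\|_1\leq\lambda\|f\|_2$. Equality holds
if and only if $f$ is a multiple of $z$.
\end{lemma}

\begin{proof}
For $f=\sum_{n\geq1}a_nz^n$, the Cauchy--Schwarz inequality gives
$$\|f\|_1^2\leq\int_\D|z|\dd\mu\int_\D\frac{|f|^2}{|z|}\dd\mu
 =\frac43\sum_{n\geq1}\frac{|a_n|^2}{2n+1}
 \leq\frac89\sum_{n\geq1}\frac{|a_n|^2}{n+1}=\lambda^2\|f\|_2^2\,.$$
The second inequality is strict unless $f=a_1z$, and in that case both are
equalities.
\end{proof}

\subsection{The counting function}
Define
\begin{equation}\label{eq:eta}
 \eta(y)\coloneqq e^{-2y}-1+2y=4y^2\int_0^1(1-s)e^{-2sy}\dd s\,,\qquad y\in\R\,.
\end{equation}
This function is convex and is an increasing bijection of $[0,\infty)$. For
$y\geq0$ we have $|\eta(y)-2y|\leq1$ and
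\begin{equation}\label{eq:etabounds}
 \frac{2y^2}{1+y}\leq\eta(y)\leq\frac{2y^2}{1+2y/3}\,.
\end{equation}
The lower bound is equivalent to $e^{-2y}\geq(1-y)/(1+y)$. For the upper bound,
note that $2y^2-(1+2y/3)\eta(y)$ vanishes at $0$ together with its derivative,
and that its second derivative is $\frac43(1-(1+2y)e^{-2y})\geq0$.

From now until the end of Section \ref{sec:shifted}, \emph{$f$ is a polynomial of
degree $d\geq1$ with $f(0)=1$.} For $w\neq1$, let $z_1(w),\dots,z_d(w)\in\CC$ be
the solutions of $f(z)=w$, counted with multiplicity, and set
$$y_j(w)\coloneqq\log_+\frac1{|z_j(w)|}\qquad\text{and}\qquad
 N(w)\coloneqq\sum_{j=1}^d\eta(y_j(w))\,.$$
The function $N$ has compact support and is continuous on $\CC\setminus\{1\}$.
We denote the mean of a function $g$ over the circle $|w|=\rho$ by $[g]_\rho$.

\begin{lemma}\label{lem:green}
For every $b>0$,
\begin{equation}\label{eq:Ib}
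 I_b\coloneqq\|f\|_1-1-\frac b4\big(\|f\|_2^2-1\big)
 =\frac12\int_0^\infty(1-b\rho)[N]_\rho\dd\rho\,.
\end{equation}
\end{lemma}

\begin{proof}
The function $\eta(-\log|z|)=|z|^2-1-2\log|z|$ vanishes on $\partial\D$ together
with its gradient, and its Laplacian is $4-4\pi\delta_0$. For $\ell\in\{1,2\}$
we have $\Delta|f|^\ell=\ell^2|f|^{\ell-2}|f'|^2$ in the sense of distributions.
Green's formula and the substitution $w=f(z)$ give
$$\|f\|_\ell^\ell-1
 =\frac{\ell^2}{4\pi}\int_\D\eta(-\log|z|)\,|f|^{\ell-2}|f'|^2\dd A
 =\frac{\ell^2}2\int_0^\infty\rho^{\ell-1}[N]_\rho\dd\rho\,.$$
Combining the two values of $\ell$ proves \eqref{eq:Ib}.
\end{proof}

\section{A subharmonic transform of the counting function}\label{sec:3}

The weight in \eqref{eq:Ib} changes sign. We therefore need upper bounds for $N$
near the origin and lower bounds elsewhere. Both will follow from properties of
$$Y\coloneqq\eta^{-1}(N)\geq0\qquad\text{and}\qquad
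 Z(w)\coloneqq Y(w)+\log|1-w|\,.$$

\subsection{Subharmonicity}
Since $\eta^{-1}$ is concave, the next lemma is stronger than the subharmonicity
of $N$ on $\CC\setminus\{1\}$.

\begin{lemma}\label{lem:sub}
The function $Z$ extends to a locally bounded subharmonic function on $\CC$.
\end{lemma}

\begin{proof}
\emph{Step 1: A convex function of the preimages.}
We claim that $\Phi(y)\coloneqq\eta^{-1}\big(\sum_j\eta(y_j)\big)$ is convex on
$[0,\infty)^d$. By continuity it suffices to consider $y\in(0,\infty)^d$. Let
$\dot\Phi$ and $\ddot\Phi$ be the derivatives in a direction $\xi\in\R^d$. Then
$$\eta'(\Phi)\dot\Phi=\sum_j\eta'(y_j)\xi_j\qquad\text{and}\qquad
 \eta'(\Phi)\ddot\Phi=\sum_j\eta''(y_j)\xi_j^2-\eta''(\Phi)\dot\Phi^2\,.$$
By the Cauchy--Schwarz inequality, $\ddot\Phi\geq0$ follows from
\begin{equation}\label{eq:superadd}
 \sum_j\frac{\eta'(y_j)^2}{\eta''(y_j)}\leq\frac{\eta'(\Phi)^2}{\eta''(\Phi)}\,.
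\end{equation}
To prove this, observe that
$$\frac{\eta'(y)^2}{\eta''(y)}=e^{2y}+e^{-2y}-2
 =\eta(y)\Big(1+\frac{\eta(-y)}{\eta(y)}\Big)\,.$$
The integral in \eqref{eq:eta} shows that $\eta(-y)/\eta(y)$ increases for $y>0$.
Since $y_j\leq\Phi$ and $\sum_j\eta(y_j)=\eta(\Phi)$, we obtain
\eqref{eq:superadd}.

\emph{Step 2: Composition.}
Away from $1$ and the critical values of $f$, the roots $z_j$ are locally
holomorphic and nonzero, so the functions $y_j$ are locally subharmonic. The
function $\Phi$ is convex and nondecreasing in each variable. Hence
$Y=\Phi(y_1,\dots,y_d)$ and $Z$ are subharmonic outside a finite set.

The function $Z$ is continuous on $\CC\setminus\{1\}$. Near $w=1$ the roots are
bounded, and $\prod_j|z_j(w)|$ is a constant multiple of $|1-w|$. Thus
$$Y=\sum_jy_j+O(1)=-\log|1-w|+O(1)\,.$$
So $Z$ is locally bounded, and its finitely many singularities are removable.
\end{proof}

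By Lemma \ref{lem:sub}, the function
\begin{equation}\label{eq:x}
 x(\rho)\coloneqq[Z]_\rho=[Y]_\rho+\log_+\rho
\end{equation}
is nondecreasing. It also satisfies $x(\rho)\geq\log_+\rho$. Jensen's inequality
now gives the lower bound
\begin{equation}\label{eq:outer}
 [N]_\rho\geq\eta\big((x(c)-\log_+\rho)_+\big)\qquad\text{for }\rho\geq c>0\,.
\end{equation}

\subsection{An upper bound near the origin}
The radius $c$ in the next lemma is chosen so that
\begin{equation}\label{eq:moments}
 \int_0^c(1-b\rho)\rho^2\dd\rho=0\qquad\text{and}\qquad
 \int_0^c(1-b\rho)\dd\rho=\frac4{9b}\,.
\end{equation}

\begin{lemma}\label{lem:inner}
Let $b>0$ and $c=4/(3b)$. Then
$$\int_0^c(1-b\rho)[N]_\rho\dd\rho
 \leq\int_0^c(1-b\rho)\big(\eta(x(c))-2\log_+\rho\big)\dd\rho\,.$$
\end{lemma}

\begin{proof}
Set $U(\rho)\coloneqq[N]_\rho+2\log_+\rho$, and fix $0<\rho<r\leq c$. Let $H$ be
the Poisson integral of $Z$ in the disk $|w|<r$, let $\widetilde H$ be a
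harmonic conjugate, and define
$$G(w)\coloneqq(1-w)\,e^{-H(w)-i\widetilde H(w)}\,.$$
This function is bounded and holomorphic. It satisfies $|G(0)|=e^{-x(r)}$, and
$|G|=e^{-Y}$ almost everywhere on $|w|=r$. Since $Z\leq H$, we have
$0\leq Y\leq-\log|G|$ in the disk, and hence
$$N=\eta(Y)\leq|G|^2-1-2\log|G|\,.$$
We average this over $|w|=\rho$. We have $[-\log|G|]_\rho=x(r)-\log_+\rho$, and
Parseval's identity gives
$$[|G|^2]_\rho-|G(0)|^2\leq\frac{\rho^2}{r^2}\big([e^{-2Y}]_r-e^{-2x(r)}\big)
 =\frac{\rho^2}{r^2}\big(U(r)-\eta(x(r))\big)\,.$$
Consequently,
$$U(\rho)\leq\Big(1-\frac{\rho^2}{r^2}\Big)\eta(x(r))+\frac{\rho^2}{r^2}U(r)\,.$$
As $0\leq x(r)\leq x(c)$, we may replace $x(r)$ by $x(c)$ on the right. This
shows that
$$T(\rho)\coloneqq\frac{U(\rho)-\eta(x(c))}{\rho^2}$$
is nondecreasing on $(0,c]$. By \eqref{eq:moments},
$$\int_0^c(1-b\rho)\rho^2T(\rho)\dd\rho
 =\int_0^c(1-b\rho)\rho^2\big(T(\rho)-T(1/b)\big)\dd\rho\leq0\,,$$
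which is the assertion.
\end{proof}

\section{The inequality in the Bergman space}\label{sec:4}

\subsection{Concentric circles}
For $t\geq1$, define
\begin{equation}\label{eq:alphabeta}
 \beta(t)\coloneqq\frac{t^2+t^{-2}}2-1\qquad\text{and}\qquad
 \alpha(t)\coloneqq\frac{2t}3+\frac1{3t^2}-1
 =\frac{2(2t+1)}{3(t+1)^2}\,\beta(t)\,.
\end{equation}

\begin{proposition}\label{prop:concentric}
Let $b>0$, $c=4/(3b)$, and $t=e^{x(c)}$. If $b\geq4/3$, then
\begin{equation}\label{eq:largeb}
 I_b\leq\alpha(t)-\frac b4\beta(t)\,.
\end{equation}
If $b\leq4/3$, then
\begin{equation}\label{eq:smallb}
 \|f\|_1\leq\frac b4\|f\|_2^2+\frac8{9b}+\frac3{64}\,.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:x} we have $t\geq\max\{1,c\}$. In \eqref{eq:Ib} we use
Lemma \ref{lem:inner} on $(0,c)$. On $(c,\infty)$, where $1-b\rho<0$, we use
\eqref{eq:outer}. Recall that $\eta(\log(t/\rho))=\rho^2/t^2-1+2\log(t/\rho)$.

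\emph{Step 1: The case $b\geq4/3$.}
Here $c\leq1$, and we obtain
$$2I_b\leq\eta(\log t)\int_0^1(1-b\rho)\dd\rho
 +\int_1^t(1-b\rho)\,\eta\Big(\log\frac t\rho\Big)\dd\rho
 =2\alpha(t)-\frac b2\beta(t)\,.$$

\emph{Step 2: The case $b\leq4/3$.}
Now $c\geq1$. On $(0,c)$ we write
$$\eta(\log t)-2\log_+\rho
 =\eta\Big(\log\frac t\rho\Big)+\frac{1-\rho^2}{t^2}+2\log\min\{\rho,1\}\,.$$
With \eqref{eq:moments}, this gives
\begin{align*}
 2I_b&\leq\int_0^t(1-b\rho)\,\eta\Big(\log\frac t\rho\Big)\dd\rho
 +\frac4{9bt^2}+2\int_0^1(1-b\rho)\log\rho\dd\rho\\
 &=\frac{4t}3-\frac{bt^2}4+\frac4{9bt^2}-2+\frac b2\,.
\end{align*}
Put $\sigma\coloneqq3bt/8$. Then $\sigma\geq1/2$ because $t\geq c$, and
$$\|f\|_1-\frac b4\|f\|_2^2-\frac8{9b}
 \leq\frac b{32\sigma^2}-\frac{8(1-\sigma)^2}{9b}
 \leq\frac1{24\sigma^2}-\frac23(1-\sigma)^2\,.$$
For $\sigma\geq1$ the right side is at most $1/24$. For $1/2\leq\sigma\leq1$ we
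use
$$\frac1{\sigma^2}=1+2(1-\sigma)+\frac{1+2\sigma}{\sigma^2}(1-\sigma)^2
 \leq1+2(1-\sigma)+8(1-\sigma)^2\,.$$
The right side is then at most
$\frac1{24}+\frac1{12}(1-\sigma)-\frac13(1-\sigma)^2\leq\frac3{64}$.
\end{proof}

\subsection{Shifted circles}\label{sec:shifted}
Since $\alpha(t)/\beta(t)\to1/2>\lambda/2$ as $t\downarrow1$, the bound
\eqref{eq:largeb} does not imply \eqref{eq:bergman} near the constants. The
reason is that the concentric circles $|w|=\rho>1$ all enclose the pole $w=1$.
Circles shifted to the left cover more area before they reach it.

\begin{proposition}\label{prop:shifted}
We have $\|f\|_1-1\leq\frac{11}{24}\big(\|f\|_2^2-1\big)$.
\end{proposition}

\begin{proof}
Let $b=11/6$, $c=8/11$, and $x=x(c)$. We have to show $I_b\leq0$. If
$x\geq\log3$, this follows from \eqref{eq:largeb}, since
$\alpha(t)\leq\frac7{24}\beta(t)$ for $t\geq3$. So assume $x<\log3$. By
Lemma \ref{lem:inner} and \eqref{eq:moments}, it suffices to prove
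\begin{equation}\label{eq:goal}
 J\coloneqq\frac1{2\pi}\int_{|w|>c}\Big(b-\frac1{|w|}\Big)N\dd A
 \geq\frac8{33}\,\eta(x)\,.
\end{equation}

\emph{Step 1: A M\"obius change of variables.}
Substitute $w=\zeta/(1+\zeta/4)$ with $|\zeta|<4$, and denote the mean over
$|\zeta|=r$ by $\{\cdot\}_r$. Since $\zeta=w/(1-w/4)$, the disk $|w|\leq c$ is
contained in $|\zeta|\leq8/9$. The Jacobian of the substitution is $1/h$, where
$h\coloneqq|1+\zeta/4|^4$. Moreover, $1/|w|\leq1/|\zeta|+1/4$. As the integrand
in \eqref{eq:goal} is nonnegative, we find
\begin{equation}\label{eq:J}
 J\geq\int_{8/9}^4\omega(r)\,\{N/h\}_r\dd r\,,\qquad
 \omega(r)\coloneqq\frac{19r}{12}-1\,.
\end{equation}
The function
$$Z-\log|1-w/4|=Y+\log|1-3\zeta/4|$$
is subharmonic for $|\zeta|<4$ and has mean $x$ on $|w|=c$. For $r>8/9$, its
Poisson integral in $|\zeta|<r$ is a harmonic majorant on a neighborhood of
$|w|\leq c$. The value of this majorant at $w=\zeta=0$ is therefore at least $x$.
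In other words,
\begin{equation}\label{eq:xr}
 \{Y\}_r\geq x_r\coloneqq\big(x-\log_+(3r/4)\big)_+\,.
\end{equation}

\emph{Step 2: The estimate on one circle.}
With $s\coloneqq r/4+4/r$, the mean and the maximum of $h$ on $|\zeta|=r$ are
$$h_0(r)=1+\frac{r^2}4+\frac{r^4}{256}=\frac{r^2}{16}(s^2+2)
 \qquad\text{and}\qquad h_1(r)=\frac{r^2}{16}(s+2)^2\,.$$
By the Cauchy--Schwarz inequality and \eqref{eq:etabounds},
$$\{Y\}_r^2\leq\Big\{\frac{Y^2}{h(1+Y)}\Big\}_r\{h(1+Y)\}_r
 \leq\frac12\{N/h\}_r\big(h_0+h_1\{Y\}_r\big)\,.$$
The function $y\mapsto y^2/(h_0+h_1y)$ increases on $[0,\infty)$. Together with
\eqref{eq:xr} and $x_r\leq x$, this gives
\begin{equation}\label{eq:circle}
 \{N/h\}_r\geq\frac{2x_r^2}{h_0(r)+h_1(r)x}\,.
\end{equation}

\emph{Step 3: Integration in $r$.}
For $8/9\leq r\leq4/3$ we have $x_r=x$. Also $s\geq10/3$, so that
$5s^2-16s+2\geq0$, which means $h_1\leq\frac94h_0$. On this interval the affine
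function $\omega$ has endpoint values $11/27$ and $30/27$ and integral $82/243$.
The convex function $h_0$ lies below its chord, and $h_0(8/9)<6/5$,
$h_0(4/3)=118/81$. Hence the mean of $h_0$ with respect to $\omega(r)\dd r$ is at
most
$$\frac{52}{123}\cdot\frac65+\frac{71}{123}\cdot\frac{118}{81}
 <1.349<\frac{328}{243}\,.$$
Jensen's inequality yields
\begin{equation}\label{eq:first}
 \int_{8/9}^{4/3}\frac{2x_r^2\,\omega(r)}{h_0+h_1x}\dd r
 \geq\frac{2x^2}{1+9x/4}\cdot\frac{82}{243}\cdot\frac{243}{328}
 =\frac{2x^2}{1+9x/4}\cdot\frac14\,.
\end{equation}
For $4/3\leq r<4$, the quotient
$$\frac{r\,\omega(r)}{h_0+h_1x}=\frac{16\,(19/12-1/r)}{s^2+2+(s+2)^2x}$$
increases with $r$, because $s$ decreases. At $r=4/3$ it is at least
$\frac{120}{118}(1+9x/4)^{-1}$. Substituting $r=\frac43e^y$ and recalling
$x<\log3$, we obtain
\begin{equation}\label{eq:second}
 \int_{4/3}^4\frac{2x_r^2\,\omega(r)}{h_0+h_1x}\dd r
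 \geq\int_0^x\frac{2(x-y)^2}{1+9x/4}\dd y=\frac{2x^2}{1+9x/4}\cdot\frac x3\,.
\end{equation}
By \eqref{eq:J}, \eqref{eq:circle}, \eqref{eq:first}, \eqref{eq:second}, and the
upper bound in \eqref{eq:etabounds},
$$J\geq\frac{(1/4+x/3)(1+2x/3)}{1+9x/4}\,\eta(x)\,.$$
Finally,
$$\Big(\frac14+\frac x3\Big)\Big(1+\frac{2x}3\Big)
 -\frac8{33}\Big(1+\frac{9x}4\Big)=\frac1{132}-\frac x{22}+\frac{2x^2}9>0\,,$$
since the discriminant $\frac1{484}-\frac2{297}$ is negative. This proves
\eqref{eq:goal}.
\end{proof}

\subsection{Combining the bounds}

\begin{proof}[Proof of Theorem \ref{thm:bergman}]
Constants give equality, and Lemma \ref{lem:zero} covers the case $f(0)=0$.
Taylor polynomials converge in $A^2(\D)$. By homogeneity we may thus assume that
$f$ is a nonconstant polynomial with $f(0)=1$. Set $L\coloneqq\|f\|_2>1$ and
$$L_0\coloneqq\tfrac{24}{11}\lambda-1=1.05703\ldots\,.$$
We have to prove $\|f\|_1-1\leq\lambda(L-1)$.

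\emph{Step 1: The range $L\leq L_0$.}
Proposition \ref{prop:shifted} gives
$\|f\|_1-1\leq\frac{11}{24}(L+1)(L-1)\leq\lambda(L-1)$.

\emph{Step 2: The range $L_0\leq L\leq4/3$.}
The function $\ell(t)\coloneqq\sqrt{1+\beta(t)}$ is increasing and convex on
$[1,\infty)$. Define $\tau$ by $\ell(\tau)=L$. Since $\ell(1.27)<1.057$ and
$\ell(1.81)>4/3$, we have $1.27<\tau<1.81$. The quotient
$$\frac{4\alpha'(t)}{\beta'(t)}=\frac83\Big(1+\frac{t^3}{1+t+t^2}\Big)^{-1}$$
is decreasing and exceeds $4/3$ at $t=1.81$. Let $b$ be its value at $\tau$. Then
$b>4/3$, and $\alpha-\frac b4\beta$ attains its maximum over $[1,\infty)$ at
$\tau$. As $\beta(\tau)=L^2-1$, estimate \eqref{eq:largeb} gives
$$\|f\|_1-1\leq\alpha(\tau)=\frac{2(2\tau+1)}{3(\tau+1)^2}(L+1)(L-1)\,.$$
It remains to verify that
$$1+\ell(t)\leq\sqrt2\,\frac{90t+171}{196}\leq\sqrt2\,\frac{(t+1)^2}{2t+1}
 \qquad\text{for }1.27\leq t\leq2\,.$$
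The middle term is the tangent at $t=5/4$ to the convex function on the right,
which proves the second inequality. By convexity of $\ell$, the first one only
needs to be checked at the endpoints. At $t=1.27$ its two sides are separated by
$2.057$, and at $t=2$ by $2.5$.

\emph{Step 3: The range $L\geq4/3$.}
Since $\lambda^2=8/9$, estimate \eqref{eq:smallb} can be written as
$$\|f\|_1\leq\lambda L+\frac b4\Big(L-\frac{2\lambda}b\Big)^2+\frac3{64}\,.$$
If $L\geq\sqrt2$, we take $b=2\lambda/L\leq4/3$, and the middle term vanishes.
Otherwise we take $b=4/3$, and it is at most $\frac13(\sqrt2-\frac43)^2<0.003$.
As $\frac3{64}+0.003<0.05<\kappa$, the proof is complete.
\end{proof}

\section{Completion of the proof}\label{sec:5}

\subsection{The optimal constant on the disk}
We use Theorem \ref{thm:bergman} in the following dual form.

\begin{lemma}\label{lem:dual}
Let $|v|=1$ almost everywhere on $\D$, and set $m\coloneqq|\int_\D v\dd\mu|$. Then
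\begin{equation}\label{eq:dual}
 \|P_0v\|_2^2+(m-\kappa)_+^2\leq\frac89\,.
\end{equation}
If $m=0$ and equality holds, then $v=Rz/|z|$ for a constant $R$ of modulus one.
\end{lemma}

\begin{proof}
After a rotation of $v$ we have $\int_\D v\dd\mu=m$. For
$f\coloneqq(m-\kappa)_++P_0v$, Theorem \ref{thm:bergman} gives
$$\|f\|_2^2+\kappa f(0)=\langle f,v\rangle\leq\|f\|_1
 \leq\lambda\|f\|_2+\kappa f(0)\,.$$
Thus $\|f\|_2\leq\lambda$, which is \eqref{eq:dual}. If $m=0$ and
$\|f\|_2=\lambda$, both inequalities above are equalities. Then $v=f/|f|$, and
$f$ is a multiple of $z$ by Lemma \ref{lem:zero}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disk}]
Set
$$k\coloneqq\sqrt{18/17}\,,\qquad
 \varepsilon\coloneqq1-\frac1k=0.0281\ldots\,,\qquad
 C\coloneqq\frac1\varepsilon=18+3\sqrt{34}\,.$$

\emph{Step 1: The inequality.}
Let $u\in H^1(\D;\CC)$ and $a\coloneqq|\int_\D p\dd\mu|$. By \eqref{eq:LE},
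$$S\coloneqq\frac{C\mathcal E(u)-\mathcal L(u)}{C-1}
 =\|p\|_2^2+\|q\|_2^2+1-2k\|p\|_1+2k\varepsilon a\,.$$
Let $v=p/|p|$ where $p\neq0$ and $v=1$ elsewhere, and let $m$ be as in
Lemma \ref{lem:dual}. Then
$$\|p\|_1=\langle p,v\rangle\leq ma+\operatorname{Re}\langle P_0p,P_0v\rangle
 +\operatorname{Re}\langle Qp,Qv\rangle\,.$$
We insert this bound and complete the squares. Using
$\|p\|_2^2=a^2+\|P_0p\|_2^2+\|Qp\|_2^2$ and $\|Qv\|_2^2=1-m^2-\|P_0v\|_2^2$, we
arrive at
\begin{equation}\label{eq:squares}
\begin{aligned}
 S\geq{}&\big(\|q\|_2^2-\|Qp\|_2^2\big)+\|P_0p-kP_0v\|_2^2
  +2\big\|Qp-\tfrac k2Qv\big\|_2^2\\
 &+\big(a^2-2k(m-\varepsilon)a+k^2(m-\varepsilon)_+^2\big)\\
 &+\frac{k^2}2\Big(\frac89-\|P_0v\|_2^2-(m-\kappa)_+^2\Big)+\frac{k^2}2\,g(m)\,,
\end{aligned}
\end{equation}
where
$$g(m)\coloneqq m^2+(m-\kappa)_+^2-2(m-\varepsilon)_+^2\,.$$
Note that $\varepsilon<\kappa<3\varepsilon$. For $0<m\leq\kappa$ we therefore
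have $(m-\varepsilon)_+\leq2m/3$, and so $g(m)\geq m^2/9$. On $[\kappa,1]$ the
function $g$ is affine, with $g(1)=1+\frac89-\frac{17}9=0$. Hence $g>0$ on
$(0,1)$ and $g(0)=g(1)=0$. By Lemmas \ref{lem:pq} and \ref{lem:dual}, all six
terms in \eqref{eq:squares} are nonnegative. This proves
$\mathcal L(u)\leq C\mathcal E(u)$.

\emph{Step 2: Sharpness.}
The map $u_*=\frac k3(r+r^2)e^{2i\theta}$ has
\begin{equation}\label{eq:ustar}
 \partial u_*=\frac k2\Big(1+\frac{4r}3\Big)e^{i\theta}\qquad\text{and}\qquad
 \bar\partial u_*=-\frac k6\,e^{3i\theta}\,.
\end{equation}
For this map, $a=0$, $\|p\|_2^2+\|q\|_2^2=(\frac{11}{12}+\frac1{36})k^2=1$, and
$\|p\|_1=\frac{17}{18}k=1/k$. Thus $\mathcal L(u_*)=2$ and
$\mathcal E(u_*)=2\varepsilon$, so $C(\D)=C$. Composition with a rigid motion
changes neither $\mathcal L$ nor $\mathcal E$, and both vanish on rigid motions.

\emph{Step 3: The cases of equality.}
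Suppose that $S=0$. Then every term in \eqref{eq:squares} vanishes, and in
particular $m\in\{0,1\}$. If $m=1$, then $v$ is constant. It follows that
$P_0p=Qp=q=0$ and $a=k(1-\varepsilon)=1$, so $u$ is a rigid motion.

If $m=0$, then $a=0$, and Lemma \ref{lem:dual} gives $v=Rz/|z|$. Since
$Pv=\frac43Rz$, we find
$$p=kPv+\tfrac k2Qv=\tfrac k2(v+Pv)=R\,\partial u_*\,.$$
Both $u$ and $Ru_*$ have $S=0$, so both satisfy $\|q\|_2=\|Qp\|_2$. By the
uniqueness in Lemma \ref{lem:pq}, they differ by a constant.
\end{proof}

\subsection{Other domains}\label{sec:shape}

\begin{proof}[Proof of Theorem \ref{thm:shape}]
By Theorem \ref{thm:disk} we may assume that $\Omega$ is not a disk, and we have
to prove strict inequality.

\emph{Step 1: Centering.}
Let $\psi:\Omega\to\D$ be conformal. For $a\in\overline\D$, put
$\psi_a\coloneqq(\psi-a)/(1-\bar a\psi)$. The map
$a\mapsto\int_\Omega\psi_a/|\psi_a|\dd\mu$ is continuous on $\overline\D$ by
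dominated convergence, and it equals $-a$ on $\partial\D$. By Brouwer's theorem
it has a zero in $\D$. Replacing $\psi$ by the corresponding $\psi_a$, we may
assume that $v\coloneqq\psi/|\psi|$ has mean zero on $\Omega$.

\emph{Step 2: Transplantation.}
Write $(\psi^{-1})'=\sum_{n\geq0}c_nz^n$. The numbers
$\gamma_n\coloneqq\pi|c_n|^2/((n+1)|\Omega|)$ sum to one. Since $\Omega$ is not a
disk, $\gamma_n>0$ for some $n\geq1$. As $\psi\in A^2(\Omega)$, we obtain
\begin{align*}
 \delta\coloneqq\|Qv\|_2^2\leq\big\|v-\tfrac43\psi\big\|_2^2
 &=\sum_{n\geq0}\gamma_n(2n+2)\int_0^1\Big(1-\frac{4r}3\Big)^2r^{2n+1}\dd r\\
 &=\sum_{n\geq0}\gamma_n\Big(\frac19-\frac{8n}{9(n+2)(2n+3)}\Big)<\frac19\,.
\end{align*}

\emph{Step 3: The test map.}
Let $\nu\coloneqq\sqrt{1-\delta/2}$, so that $\nu>\sqrt{17/18}$.
Lemma \ref{lem:pq} provides $u\in H^1(\Omega;\CC)$ with
$$p=\nu^{-1}\big(Pv+\tfrac12Qv\big)\qquad\text{and}\qquad\|q\|_2=\|Qp\|_2\,.$$
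Then $p$ has mean zero, $\|p\|_2^2+\|q\|_2^2=1$, and
$\|p\|_1\geq\langle p,v\rangle=\nu$. By \eqref{eq:LE},
$$\mathcal L(u)=2\qquad\text{and}\qquad
 \mathcal E(u)\leq2(1-\nu)<\frac2{18+3\sqrt{34}}\,.$$
Hence $C(\Omega)>18+3\sqrt{34}$.
\end{proof}

\end{document}
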